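\documentclass{amsart}
\usepackage[numbers,square]{natbib}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tcov}{\tau_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{problem}{Problem}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newenvironment{step}[1][\textsc{Step}]
{\begin{trivlist}\item[\hskip \labelsep {\textsc{#1}}]}{\end{trivlist}}

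\begin{document}

\title{Extremes of Gaussian Processes on Electrical Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the effective resistance of an arbitrary finite network. We give formulas in terms of $\Gamma$ for the leading order of two quantities: the logarithm of the exponent function of the Brown--Resnick process $M_\Gamma$, and the expected maximum of the Gaussian free field. The error bounds involve absolute constants only. For free fields, this replaces the two-sided bounds of the majorizing measure theorem by an asymptotic equality. It also yields an asymptotic formula for the cover time of any sequence of graphs whose hitting times are negligible compared with the cover time.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Consider the pointwise maximum of many independent Gaussian processes on a set $T$. Extending the work of Brown and Resnick~\cite{BR} and of H\"usler and Reiss~\cite{HR}, Kabluchko~\cite{K} determined its possible limits. Apart from affine normalization, deterministic drifts and a splitting of $T$ into independent blocks, they are the Brown--Resnick processes
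$$
M_\Gamma(t)=\max_{i\in\N}\,(U_i+W_i(t)-\sigma^2(t)/2),\qquad t\in T;
$$
see also~\cite{KSH}. Here $\{U_i\}$ is a Poisson process with intensity $e^{-u}du$, and the $W_i$ are independent copies of a zero-mean Gaussian process $W$ with variance $\sigma^2$ and incremental variance $\Gamma(t_1,t_2)=\E(W(t_1)-W(t_2))^2$. By~\cite[Theorem~2.1]{K}, the law of $M_\Gamma$ depends on $\Gamma$ alone. Our purpose is to make this dependence explicit when $T$ is large.

Let $T$ be finite and $y\in\R^T$. Then $\P[\forall t: M_\Gamma(t)\le y_t]=\exp(-\vartheta_\Gamma(y))$, where
\begin{equation}\label{eq:theta}
\vartheta_\Gamma(y)=\E\max_{t\in T}e^{W(t)-\sigma^2(t)/2-y_t}
\end{equation}
is the \textit{exponent function}. In particular, $\max_t M_\Gamma(t)$ is a Gumbel variable shifted by the logarithm of the \textit{extremal coefficient} $\vartheta_\Gamma(0)$.

\begin{problem}\label{prob:br}
Express the leading order of $\log\vartheta_\Gamma$ in terms of $\Gamma$.
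\end{problem}
\begin{problem}\label{prob:max}
Express the leading order of $\E\max_{t\in T}W(t)$ in terms of $\Gamma$.
\end{problem}

Both quantities are understood \textit{up to multiplicative constants}. For the second one this is the majorizing measure theorem of Fernique and Talagrand~\cite{T}, which was recently recast in terms of rate-distortion functions by Liu~\cite{Liu} and Zadik~\cite{Zad}. For the extremal coefficient, which is a Wills functional~\cite{V}, see Mourtada~\cite{Mou}. The leading constant has been found model by model, for instance for trees~\cite{LP}, for generalized random energy models~\cite{BK} and for the planar free field~\cite{BDG}.

We solve both problems whenever $\Gamma$ is the effective resistance of an electrical network, so that $W$ is a Gaussian free field. We assume \textit{no regularity} of the network: it need not have bounded degrees, symmetries, volume growth estimates or a hierarchical structure. For a probability measure $\mu$ on $T$ and $s>0$, let
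\begin{equation}\label{eq:Lambda}
\Lambda_\mu(s)=\min_\pi\Big\{D(\pi\|\mu\otimes\mu)+\frac{s^2}4\sum_{t_1,t_2}\pi(t_1,t_2)\Gamma(t_1,t_2)\Big\},
\end{equation}
where $D$ is the relative entropy and $\pi$ runs over the couplings of $\mu$ with itself. Up to the constant $1/4$, this is the penalized rate-distortion function used in~\cite{Liu,Zad}. For $\lambda\ge0$ put
\begin{equation}\label{eq:R}
\RR_\lambda(\mu)=\int_\lambda^\infty\frac{\Lambda_\mu(s)}{s^2}\,ds,\qquad
\RR_\lambda=\sup_\mu\RR_\lambda(\mu),\qquad
\Delta^2=\max_{t_1,t_2}\Gamma(t_1,t_2).
\end{equation}
We prove that, uniformly over all networks,
$$
\log\vartheta_\Gamma(0)=\RR_1+O\big(\RR_1^{1/2}\big),\qquad
\E\max_{t\in T}W(t)=\RR_0+O\big(\RR_0^{1/3}\Delta^{2/3}\big).
$$
The second formula gives the leading order exactly when $\Delta=o(\RR_0)$, which is the regime in which the maximum is concentrated. For general negative-definite kernels it is false; see Example~\ref{ex:cube}.

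Problem~\ref{prob:max} for networks is equivalent to a classical question on random walks. Ding, Lee and Peres~\cite{DLP} determined the cover time $\tcov$ of a graph $(T,\EE)$ up to constants, in terms of Talagrand's functional. Ding~\cite{Ding} and Zhai~\cite{Zhai} proved that it is asymptotic to $|\EE|(\E\max W)^2$ when hitting times are negligible. The last expectation can be approximated algorithmically~\cite{Meka}, but we are not aware of an earlier formula for it that is valid on all graphs. We obtain $\tcov\sim|\EE|\RR_0^2$. For a vertex-transitive graph and any vertex $t_0$ this reads
\begin{equation}\label{eq:intro_cov}
\tcov\sim|\EE|\bigg(\int_0^\infty-\log\Big(\frac1{|T|}\sum_{t\in T}e^{-s^2\Gamma(t_0,t)/4}\Big)\frac{ds}{s^2}\bigg)^2 .
\end{equation}

In Section~\ref{sec:res} we attach a system of scales to every network and every measure on it. There we state Theorem~\ref{theo:lower}, the lower bound on which everything else rests. Sections~\ref{sec:br} and~\ref{sec:gff} treat Problems~\ref{prob:br} and~\ref{prob:max}. Section~\ref{sec:ex} is devoted to transitive graphs and examples, and Section~\ref{sec:proof} to the proof of Theorem~\ref{theo:lower}. The letter $C$ denotes absolute constants, and $\langle\mu,y\rangle=\sum_t\mu(t)y_t$.

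\section{Resistance kernels and their scales}\label{sec:res}
\subsection{Resistance kernels}
A \textit{network} is a finite connected graph with vertex set $T$, $|T|\ge2$, and positive conductances on its edges. Its Laplacian $L$ is the symmetric matrix with zero row sums whose off-diagonal entries are the conductances taken with a minus sign. Let $L^+$ be the Moore--Penrose inverse of $L$.

\begin{definition}
A kernel $\Gamma$ on a finite set $T$ is a \textit{resistance kernel} if, for some network on $T$,
$$
\Gamma(t_1,t_2)=L^+(t_1,t_1)+L^+(t_2,t_2)-2L^+(t_1,t_2).
$$
A kernel on an infinite set is a resistance kernel if all its finite restrictions are.
\end{definition}

\begin{example}
Tree metrics are resistance kernels. So is $|t_1-t_2|^\alpha$ on $\R$ for $0<\alpha\le1$, which comes from the symmetric $(1+\alpha)$-stable process~\cite{Kig}. These are the kernels obtained in~\cite[Theorem~5.1]{K} from maxima of fractional Brownian motions. In multivariate extreme value theory, resistance kernels parametrize the totally positive H\"usler--Reiss distributions~\cite{REZ}.
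\end{example}

We identify a nonzero measure $\nu$ on $T$ with a diagonal matrix and define the \textit{Green function} $G_\nu=(L+\nu)^{-1}$. The following properties are standard.

\begin{lemma}\label{lem:green}
Let $\nu$ and $\nu'$ be nonzero measures on $T$. Then:
\begin{enumerate}
\item\label{g1} $0\le G_\nu(t_1,t_2)\le G_\nu(t_1,t_1)$ and $\sum_{t_2}G_\nu(t_1,t_2)\nu(t_2)=1$;
\item\label{g2} $G_\nu-G_{\nu'}=G_\nu(\nu'-\nu)G_{\nu'}$; if $\nu\le\nu'$, this matrix is positive semidefinite and has nonnegative entries;
\item\label{g3} if $\Gamma_\nu$ is the incremental variance of a Gaussian vector with covariance $G_\nu$, then $\Gamma-\Gamma_\nu$ is negative definite.
\end{enumerate}
\end{lemma}
\begin{proof}
The matrix $L+\nu$ is positive definite with nonpositive off-diagonal entries, so its inverse has nonnegative entries. The function $G_\nu(t_1,\cdot)$ is subharmonic away from $t_1$, and hence largest at $t_1$. The identity in part~\ref{g1} holds because $L$ annihilates constants. Part~\ref{g2} is the resolvent identity, combined with the fact that inversion reverses the order of positive definite matrices. Finally, if $\sum_ta_t=0$, then
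$$
a^\top G_\nu a=\sup_f\,(2a^\top f-f^\top(L+\nu)f)\le\sup_f\,(2a^\top f-f^\top Lf)=a^\top L^+a,
$$
which is part~\ref{g3}.
\end{proof}

\subsection{The scales of a measure}
Let $\mu$ be a probability measure on $T$ with support $T_\mu$. For $t\in T_\mu$ and $k=0,1,\ldots$ put
$$
v_k(t)=G_{e^k\mu}(t,t).
$$
This is the resistance between $t$ and the ground when each vertex $t'$ is grounded through the conductance $e^k\mu(t')$. By Lemma~\ref{lem:green}, $v_k(t)$ is nonincreasing in $k$ and $0<v_k(t)\le e^{-k}/\mu(t)$. Define
\begin{equation}\label{eq:ell}
\ell_t(s)=\min_{k\ge0}\Big(k+\frac{s^2}2v_k(t)\Big),\qquad
\GG(\mu)=\sum_{t\in T_\mu}\mu(t)\int_1^\infty\frac{\ell_t(s)}{s^2}\,ds.
\end{equation}

\begin{theorem}\label{theo:lower}
Let $\Gamma$ be a resistance kernel on a finite set $T$. For every probability measure $\mu$ on $T$, every $y\in\R^T$ and every $\eps\in(0,1/2]$,
$$
\log\vartheta_\Gamma(y)\ge(1-2\eps)\GG(\mu)-\langle\mu,y\rangle-C/\eps .
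$$
\end{theorem}
\begin{remark}
The matrix $G_{e^k\mu}$ is the covariance of the part of the field lying beyond scale $k$. Its entries are nonnegative and their $\mu\otimes\mu$-average is exactly $e^{-k}$. Thus the proportion of pairs that are still noticeably correlated beyond scale $k$ is at most of order $e^{-k}$, as in a branching random walk with branching number $e$. This property holds on every network, and it replaces all geometric assumptions.
\end{remark}

\section{Brown--Resnick processes}\label{sec:br}
This section solves Problem~\ref{prob:br}; the result is Theorem~\ref{theo:main}. We first describe the optimal coupling in~\eqref{eq:Lambda} and prove an upper bound. In these two preparatory subsections $\Gamma$ is any negative-definite kernel on a finite set $T$.

\subsection{Optimal self-couplings}
Testing~\eqref{eq:Lambda} with the diagonal coupling and with the product coupling gives
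\begin{equation}\label{eq:trivial}
0\le\Lambda_\mu(s)\le\min(\log|T|,\ s^2\Delta^2/4).
\end{equation}
In particular, the integrals in~\eqref{eq:R} converge. The next lemma is the usual Sinkhorn scaling.

\begin{lemma}\label{lem:sink}
Let $K=e^{-s^2\Gamma/4}$, taken entrywise. There is $w:T_\mu\to(0,\infty)$ such that
\begin{equation}\label{eq:sink}
w(t)\sum_{t'\in T_\mu}K(t,t')w(t')=\mu(t),\qquad t\in T_\mu.
\end{equation}
For every such $w$ we have $\Lambda_\mu(s)=2\sum_t\mu(t)\log(w(t)/\mu(t))$.
\end{lemma}
\begin{proof}
Since $K\ge0$ and $K(t,t)=1$, the function $2\sum_t\mu(t)\log w(t)-w^\top Kw$ attains its maximum on $(0,\infty)^{T_\mu}$. The maximizer satisfies~\eqref{eq:sink}. By~\eqref{eq:sink}, $\pi^*(t,t')=w(t)K(t,t')w(t')$ is a coupling of $\mu$ with itself. For any such coupling $\pi$, the expression minimized in~\eqref{eq:Lambda} equals $D(\pi\|\pi^*)+2\sum_t\mu(t)\log(w(t)/\mu(t))$.
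\end{proof}

\subsection{An upper bound}\label{sec:upper}
Bounds of the following type, with larger constants, are given in~\cite{Liu} for the expected maximum. We need the constant $1$, so we include a proof.

\begin{proposition}\label{prop:upper}
For every $y\in\R^T$, we have $\log\vartheta_\Gamma(y)\le\sup_\mu(\RR_1(\mu)-\langle\mu,y\rangle)$.
\end{proposition}

Write $W(t)=\langle x_t,Z\rangle$, where $x_t\in\R^N$ and $Z$ has the standard Gaussian law $\gamma$ on $\R^N$. Given $\mu$, let $X$ be independent of $Z$ with law $\sum_t\mu(t)\delta_{x_t}$. Denote differential entropy by $h$, and let
$$
I_\mu(s)=h(sX+Z)-h(Z).
$$
We use two known inequalities. The first is Borell's reverse hypercontractivity~\cite{Bor} with exponents $0$ and $1/2$: if $f$ is a probability density with respect to $\gamma$ and $Pf(z)=\E f((z+Z)/\sqrt2)$, then
\begin{equation}\label{eq:borell}
\int\log Pf\,d\gamma\ge2\log\int\sqrt f\,d\gamma .
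\end{equation}
The idea of using reverse hypercontractivity to bound information in a Gaussian channel is taken from~\cite{LHV}.

The second is the evolution variational inequality for the heat flow~\cite[Chapter~11]{AGS}. Let $d_2$ be the quadratic Wasserstein distance between laws, and let $\xi$ have finite second moment and finite entropy. Then, with $X_r=X+\sqrt rZ$ and $0<r<r'$,
\begin{equation}\label{eq:evi}
d_2^2(X_{r'},\xi)-d_2^2(X_r,\xi)\le\int_r^{r'}(h(X_u)-h(\xi))\,du .
\end{equation}

\begin{lemma}\label{lem:info}
We have $I_\mu(s)\le\Lambda_\mu(s)$.
\end{lemma}
\begin{proof}
By scaling we may take $s=1$. Let $K$ and $w$ be as in Lemma~\ref{lem:sink}, and let $\psi_t$ be the density of $\sqrt2x_t+Z$. Then $\int\sqrt{\psi_t\psi_{t'}}=K(t,t')$. By~\eqref{eq:sink}, $q=(\sum_tw(t)\sqrt{\psi_t})^2$ is a probability density and $\int\sqrt{q\psi_t}=\mu(t)/w(t)$.

Let $U$ have density $q$ and be independent of $Z$, and let $Q$ be the law of $(U+Z)/\sqrt2$. Fix $t\in T_\mu$ and let $f$ be the density of $U-\sqrt2x_t$ with respect to $\gamma$. Then $(U+Z)/\sqrt2-x_t$ has density $Pf$ with respect to $\gamma$. Denoting by $\gamma_t$ the law of $x_t+Z$, we obtain from~\eqref{eq:borell}
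$$
D(\gamma_t\|Q)=-\int\log Pf\,d\gamma\le-2\log\int\sqrt{q\psi_t}=2\log\frac{w(t)}{\mu(t)} .
$$
It remains to average over $\mu$ and to note that
$$
\sum_t\mu(t)D(\gamma_t\|Q)=I_\mu(1)+D\Big(\sum_t\mu(t)\gamma_t\,\Big\|\,Q\Big)\ge I_\mu(1).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}.]
Let $F(z)=\max_t(\langle x_t,z\rangle-|x_t|^2/2-y_t)$, and let $\xi$ have the law $e^F\gamma/\vartheta_\Gamma(y)$. Let $\tau$ be the index attaining the maximum in $F(\xi)$, with ties broken in a fixed order. Denote the law of $\tau$ by $\mu$ and put $\delta=h(\xi)-h(Z)$. The relative entropy of the law of $\xi$ with respect to $\gamma$ equals both $\E F(\xi)-\log\vartheta_\Gamma(y)$ and $(\E|\xi|^2-N)/2-\delta$. Hence
\begin{equation}\label{eq:gibbs}
\log\vartheta_\Gamma(y)+\langle\mu,y\rangle=\E\langle x_\tau,\xi\rangle-\frac{\E|X|^2+\E|\xi|^2}2+\frac N2+\delta .
\end{equation}

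Let $c(r)$ be the maximum of $\E\langle X_r,\xi\rangle$ over all couplings of the laws of $X_r$ and $\xi$. The function $c$ is Lipschitz in $\sqrt r$, and for $a>0$,
$$
d_2^2(X_r,a\xi)=\E|X|^2+Nr+a^2\E|\xi|^2-2ac(r).
$$
Let $r>0$ be a point at which $c$ is differentiable. Inequality~\eqref{eq:evi}, applied to $a\xi$, gives $N-2ac'(r)\le h(X_r)-h(\xi)-N\log a$. We choose $a=\sqrt r$. Since $h(X_r)=I_\mu(r^{-1/2})+h(Z)+N\log\sqrt r$, this yields
$$
c'(r)\ge\frac{N+\delta-I_\mu(r^{-1/2})}{2\sqrt r}.
$$
Integrating over $(0,1)$, substituting $s=r^{-1/2}$ and using Lemma~\ref{lem:info}, we get $c(1)-c(0)\ge N+\delta-\RR_1(\mu)$. On the other hand,
$$
c(0)\ge\E\langle x_\tau,\xi\rangle,\qquad c(1)\le(\E|X|^2+N+\E|\xi|^2)/2 .
$$
Therefore the right-hand side of~\eqref{eq:gibbs} is at most $\RR_1(\mu)$.
\end{proof}

\subsection{The asymptotic formula}
\begin{theorem}\label{theo:main}
Let $\Gamma$ be a resistance kernel on a finite set $T$. For every $y\in\R^T$,
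$$
0\le\sup_\mu\big(\RR_1(\mu)-\langle\mu,y\rangle\big)-\log\vartheta_\Gamma(y)\le C\sqrt{\RR_1}.
$$
In particular, $\RR_1-C\sqrt{\RR_1}\le\log\vartheta_\Gamma(0)\le\RR_1$.
\end{theorem}
\begin{remark}
The last assertion, as well as Theorem~\ref{theo:gff} below, extends to infinite $T$ by taking suprema over finite subsets.
\end{remark}

The link between Theorem~\ref{theo:lower} and Proposition~\ref{prop:upper} is provided by the next lemma. It shows that Green functions give almost optimal couplings.

\begin{lemma}\label{lem:link}
For a resistance kernel and every probability measure $\mu$,
$$
\RR_1(\mu)\le\GG(\mu)+4+6\log(2+\GG(\mu)).
$$
\end{lemma}
\begin{proof}
Fix $s\ge1$. For $t\in T_\mu$, let $k(t)$ attain the minimum in~\eqref{eq:ell} and let $m(t)=\lceil s^2v_{k(t)}(t)/2\rceil\ge1$. Then
\begin{equation}\label{eq:km}
k(t)+m(t)\le\ell_t(s)+1 .
\end{equation}
Split $T_\mu$ into classes according to the value of the pair $(k(t),m(t))$. Consider a class $A$ with value $(k,m)$, and set
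$$
\nu=\mu(\cdot\,|A),\qquad\eta=me^k,\qquad G=G_{e^k\mu},\qquad H=G_{\eta\nu}.
$$
By Lemma~\ref{lem:green},
$$
\pi_A(t,t')=\eta\,\nu(t)H(t,t')\nu(t')
$$
is a coupling of $\nu$ with itself. We bound its entropy and its cost in terms of $\bar H=\sum_t\nu(t)H(t,t)$.

For $t\in A$ and all $z\in T$ we have $G(z,t)\le G(t,t)\le2m/s^2$. The resolvent identity gives $H\le G+e^kH\mu G$ entrywise, so
$$
H(t,t)\le\frac{2m}{s^2}\Big(1+e^k\sum_zH(t,z)\mu(z)\Big),\qquad t\in A.
$$
We average over $\nu$ and use $\sum_t\nu(t)H(t,z)=1/\eta$. The result is
\begin{equation}\label{eq:Hbar}
\bar H\le2(m+1)/s^2 .
\end{equation}
Since $H(t,t')\le H(t,t)$ and $s\ge1$, Jensen's inequality gives
\begin{equation}\label{eq:ent}
D(\pi_A\|\nu\otimes\nu)\le\log(\eta\bar H)\le k+\log(2m(m+1)).
\end{equation}
Next, $\mathrm{Id}-\eta H\nu=HL$ and $LL^+=\mathrm{Id}-\Pi$, where all entries of $\Pi$ equal $1/|T|$. As $H\Pi$ has nonnegative entries,
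\begin{equation}\label{eq:cost}
\sum_{t,t'}\pi_A(t,t')\Gamma(t,t')=2\sum_t\nu(t)\big[(\mathrm{Id}-\eta H\nu)L^+\big](t,t)\le2\bar H .
\end{equation}

Now $\pi=\sum_A\mu(A)\pi_A$ is a coupling of $\mu$ with itself, and
$$
D(\pi\|\mu\otimes\mu)=\sum_A\mu(A)\Big(D(\pi_A\|\nu\otimes\nu)+\log\frac1{\mu(A)}\Big),
$$
where $\nu$ depends on $A$. Comparing the weights $\mu(A)$ with the probability weights $(6/\pi^2)^2(k+1)^{-2}m^{-2}$, we see that
$$
\sum_A\mu(A)\log\frac1{\mu(A)}\le1+2\sum_t\mu(t)\log\big((k(t)+1)m(t)\big).
$$
Together with~\eqref{eq:km}--\eqref{eq:cost}, this shows that
$$
\Lambda_\mu(s)\le\sum_t\mu(t)\big(\ell_t(s)+4+6\log(2+\ell_t(s))\big).
$$
Integrate against the probability measure $s^{-2}ds$ on $[1,\infty)$ and apply Jensen's inequality once more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}.]
The first inequality is Proposition~\ref{prop:upper}. For the second, fix $\mu$. By~\eqref{eq:theta}, $\log\vartheta_\Gamma(y)\ge\max_t(-y_t)\ge-\langle\mu,y\rangle$, which is enough if $\RR_1\le4$. Let $\RR_1>4$. Lemma~\ref{lem:link} implies
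$$
\GG(\mu)\ge\RR_1(\mu)-4-6\log(2+\RR_1),
$$
this being trivial when $\GG(\mu)\ge\RR_1$. Theorem~\ref{theo:lower} with $\eps=\RR_1^{-1/2}$ now gives $\log\vartheta_\Gamma(y)\ge\RR_1(\mu)-\langle\mu,y\rangle-C\sqrt{\RR_1}$.
\end{proof}

\section{Gaussian free fields}\label{sec:gff}
\subsection{The expected maximum}
Problem~\ref{prob:max} is solved by applying Theorem~\ref{theo:main} to a small multiple of $\Gamma$.

\begin{theorem}\label{theo:gff}
Let $W$ be a zero-mean Gaussian process on a finite set $T$ whose incremental variance is a resistance kernel. Then
$$
\RR_0-C\RR_0^{1/3}\Delta^{2/3}\le\E\max_{t\in T}W(t)\le\RR_0 .
$$
\end{theorem}
\begin{proof}
Subtracting $W(t_0)$ for a fixed $t_0$, we may assume that $\sigma^2\le\Delta^2$. Put $M=\E\max_tW(t)$ and let $\lambda>0$. Jensen's inequality and the Gaussian concentration inequality give
\begin{equation}\label{eq:conc}
\lambda M-\lambda^2\Delta^2/2\le\log\vartheta_{\lambda^2\Gamma}(0)\le\lambda M+\lambda^2\Delta^2/2 .
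\end{equation}
The kernel $\lambda^2\Gamma$ is again a resistance kernel, and its functional $\RR_1$ equals $\lambda\RR_\lambda$, where $\RR_\lambda$ refers to $\Gamma$. By~\eqref{eq:trivial}, $\RR_0-\lambda\Delta^2/4\le\RR_\lambda\le\RR_0$. Theorem~\ref{theo:main} and~\eqref{eq:conc} therefore yield
$$
\RR_0-\lambda\Delta^2-C\sqrt{\RR_0/\lambda}\le M\le\RR_0+\lambda\Delta^2/2 .
$$
Let $\lambda\to0$ on the right, and take $\lambda=\RR_0^{1/3}\Delta^{-4/3}$ on the left.
\end{proof}
\begin{remark}
Gluing $n$ copies of a network at one vertex produces a network whose free field, pinned at that vertex, consists of $n$ independent copies of the original field. Hence Theorem~\ref{theo:gff} also covers the overall maximum of $n$ independent free fields, with no restriction on how $n$ and the network grow.
\end{remark}

\subsection{Cover times}
Let $(T,\EE)$ be a finite connected graph with unit conductances. Let $\tcov$ be the time needed by a simple random walk, started at any fixed vertex, to visit all vertices. Let $\thit$ be the largest expected hitting time.

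\begin{theorem}\label{theo:cov}
For every finite connected graph,
$$
\E\big|\tcov-|\EE|\RR_0^2\big|\le C|\EE|\RR_0^{4/3}\Delta^{2/3}.
$$
Consequently, $\tcov/(|\EE|\RR_0^2)\to1$ in $L^1$ along every sequence of graphs with $\thit=o(\E\tcov)$.
\end{theorem}
\begin{remark}
The condition $\thit=o(\E\tcov)$ is Aldous' condition for the concentration of the cover time~\cite{Ald}.
\end{remark}
\begin{proof}[Proof of Theorem~\ref{theo:cov}.]
Let $M=\E\max_tW(t)$. Zhai~\cite[Theorem~1.1]{Zhai} proved that there are absolute constants $c,C>0$ such that for all $u\ge C$,
$$
\P\Big[\big|\tcov-|\EE|M^2\big|\ge|\EE|\big(\sqrt u\,\Delta M+u\Delta^2\big)\Big]\le Ce^{-cu}.
$$
Considering two vertices at resistance $\Delta^2$, we see that $\Delta/\sqrt{2\pi}\le M\le\RR_0$. Hence $\E|\tcov-|\EE|M^2|\le C|\EE|\Delta\RR_0$, and the first claim follows from Theorem~\ref{theo:gff}.

In particular, $\E\tcov\le C|\EE|\RR_0^2$. The commute time identity gives $|\EE|\Delta^2\le\thit$. Thus $\thit=o(\E\tcov)$ forces $\Delta=o(\RR_0)$, which proves the second claim.
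\end{proof}

\section{Examples and applications}\label{sec:ex}
\subsection{Transitive kernels}
In the presence of symmetry, both optimizations in the definition of $\RR_\lambda$ can be carried out. In particular, the next proposition proves~\eqref{eq:intro_cov}.

\begin{proposition}\label{prop:trans}
Suppose that a negative-definite kernel $\Gamma$ is invariant under a group acting transitively on the finite set $T$. Then the supremum in~\eqref{eq:R} is attained at the uniform measure, and
$$
\RR_\lambda=\int_\lambda^\infty\frac{\Lambda(s)}{s^2}\,ds,\qquad
\Lambda(s)=-\log\Big(\frac1{|T|}\sum_{t\in T}e^{-s^2\Gamma(t_0,t)/4}\Big).
$$
\end{proposition}
\begin{proof}
Let $K$ be as in Lemma~\ref{lem:sink} and $\kappa=e^{-\Lambda(s)}$. For uniform $\mu$, the function $w=\mu/\sqrt\kappa$ solves~\eqref{eq:sink}, so $\Lambda_\mu(s)=\Lambda(s)$.

For general $\mu$, extend $w$ by zero outside $T_\mu$. By Schoenberg's theorem $K$ is positive semidefinite, and the constants are eigenvectors of $K$ with eigenvalue $|T|\kappa$. Hence $1=w^\top Kw\ge\kappa(\sum_tw(t))^2$. Lemma~\ref{lem:sink} and Jensen's inequality give $\Lambda_\mu(s)\le2\log\sum_tw(t)\le\Lambda(s)$.
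\end{proof}

Matthews' inequality~\cite{Mat} states that $\E\tcov\le\thit(1+\log n)$ for a graph with $n$ vertices. For transitive graphs we can say precisely when it is sharp.

\begin{corollary}
Along a sequence of connected vertex-transitive graphs with $n=|T|\to\infty$, we have $\E\tcov\sim\thit\log n$ if and only if
$$
\sum_{t\in T}n^{-\Gamma(t_0,t)/\Delta^2}=n^{o(1)} .
$$
\end{corollary}
\begin{proof}
Hitting times on a transitive graph are symmetric, so $\thit=|\EE|\Delta^2$. Put $f(u)=\Lambda(2u\sqrt{\log n}/\Delta)/\log n$. The stated condition means that $f(1)\to1$. Moreover,
$$
\RR_0=\tfrac12\,\Delta\sqrt{\log n}\cdot J,\qquad J=\int_0^\infty f(u)u^{-2}du .
$$
The function $f$ is nondecreasing and concave as a function of $u^2$, and $f(u)\le\min(u^2,1)$. It follows that $f(u)\ge f(1)\min(u^2,1)$ for all $u$, and that $f(u)\le\min(u^2,f(1))$ for $u\le1$. Thus
$$
2f(1)\le J\le2-\big(1-\sqrt{f(1)}\big)^2 .
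$$
By Theorem~\ref{theo:cov}, $\E\tcov=(J^2/4+o(1))\,\thit\log n$, and the claim follows.
\end{proof}

\subsection{Two examples}
\begin{example}
On the torus $(\Z/n\Z)^2$ we have the classical estimate $\Gamma(0,t)=\pi^{-1}\log|t|+O(1)$ for $t\ne0$. Hence $\Lambda(s)/\log n\to\min(s^2/(4\pi),2)$. By~\eqref{eq:trivial} and dominated convergence, $\RR_0\sim\sqrt{2/\pi}\log n$. As $|\EE|=2n^2$, Theorem~\ref{theo:cov} gives $\tcov\sim\frac4\pi(n\log n)^2$, the theorem of Dembo, Peres, Rosen and Zeitouni~\cite{DPRZ}.
\end{example}

\begin{example}\label{ex:cube}
Let $T=\{0,1\}^d$ and $W(t)=\sum_it_i\xi_i$ with independent standard Gaussian $\xi_i$. Then $\Gamma$ is the Hamming distance, $\Delta=\sqrt d$ and $\E\max_tW(t)=d/\sqrt{2\pi}$. Proposition~\ref{prop:trans} and an integration by parts give
$$
\RR_0=d\int_0^\infty\frac{du}{1+e^{u^2}}\ge\frac{\sqrt\pi}4\,d .
$$
Since $\sqrt\pi/4>1/\sqrt{2\pi}$, Theorem~\ref{theo:gff} does not extend to all negative-definite kernels, not even to transitive ones which are metrics. By the proof of that theorem, the same is true of Theorem~\ref{theo:main}.
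\end{example}

\section{Proof of Theorem~\ref{theo:lower}}\label{sec:proof}
We decompose the field into independent layers and tilt each layer with a slope that depends on the point. The slopes are given by the concave hull rule known from the generalized random energy model~\cite{BK}. The tilted weights are then truncated, in the spirit of Berestycki's treatment of multiplicative chaos~\cite{Ber}. Throughout this section, $t$ and $t'$ range over $T_\mu$.

\begin{step}[Step 1.]
\textit{Decomposition into layers.} For $k\ge0$ put
$$
Q_k=G_{e^k\mu}-G_{e^{k+1}\mu},\qquad c_k(t)=Q_k(t,t)=v_k(t)-v_{k+1}(t).
$$
By Lemma~\ref{lem:green}, $Q_k$ is a covariance matrix, and
\begin{equation}\label{eq:mass}
Q_k(t,t')\ge0,\qquad\sum_{t,t'}\mu(t)\mu(t')Q_k(t,t')\le e^{-k}.
\end{equation}
Let $\phi_0,\phi_1,\ldots$ be independent zero-mean Gaussian vectors with covariances $Q_0,Q_1,\ldots$. Since $v_k(t)\to0$, the sum $\phi=\sum_k\phi_k$ has covariance $G_\mu$ on $T_\mu$.

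By part~\ref{g3} of Lemma~\ref{lem:green}, there is an independent zero-mean Gaussian process $W'$ such that $\phi+W'$ has incremental variance $\Gamma$ on $T_\mu$. The exponent function depends only on the incremental variance. So we may restrict the maximum in~\eqref{eq:theta} to $T_\mu$ and take $W=\phi+W'$. Averaging over $W'$ inside the maximum, we obtain
\begin{equation}\label{eq:Y}
\vartheta_\Gamma(y)\ge\E\max_tY_t,\qquad
Y_t=\exp\Big(-y_t+\sum_{k\ge0}\big(\phi_k(t)-c_k(t)/2\big)\Big).
\end{equation}
\end{step}

\begin{step}[Step 2.]
\textit{Choice of the slopes.} We fix $t$ and omit it from the notation. Let $k(s)$ be the smallest minimizer in~\eqref{eq:ell}. It is nondecreasing in $s$ and tends to infinity with $s$. Let $k_0=k(1)$, and for $k\ge k_0$ put
$$
\beta_k=\sup\{s\ge1:k(s)\le k\}\in[1,\infty).
$$
The sequence $\beta_k$ is nondecreasing. For almost every $s\ge1$ we have $\ell'(s)=sv_{k(s)}=s\sum_{k\ge k_0}c_k1_{s<\beta_k}$. Since $\ell(1)=k_0+v_{k_0}/2$, it follows that
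\begin{equation}\label{eq:hull}
\ell(s)=k_0+\frac12\sum_{k\ge k_0}c_k\min(s,\beta_k)^2,\qquad s\ge1.
\end{equation}
Integration gives
\begin{equation}\label{eq:g}
g:=\int_1^\infty\frac{\ell(s)}{s^2}\,ds=k_0+\sum_{k\ge k_0}c_k\Big(\beta_k-\frac12\Big).
\end{equation}
Comparing~\eqref{eq:hull} at $s=\beta_j$ with the bound $\ell(\beta_j)\le j+\beta_j^2v_j/2$, we find that
\begin{equation}\label{eq:above}
\frac12\sum_{k_0\le k<j}c_k\beta_k^2\le j-k_0,\qquad j\ge k_0.
\end{equation}
The definition of $k_0$ gives the complementary inequality
\begin{equation}\label{eq:below}
\frac12\sum_{j\le k<k_0}c_k\ge k_0-j,\qquad0\le j\le k_0.
\end{equation}

Define the slopes
$$
a_k=1\quad(k<k_0),\qquad a_k=\min\big((1-\eps)\beta_k,\,(k+1)^2\big)\quad(k\ge k_0).
$$
For $k\ge k_0$ we have $a_k\ge(1-\eps)\beta_k-\beta_k^2/(k+1)^2$. Summation by parts and~\eqref{eq:above} show that
$$
\sum_{k\ge k_0}\frac{c_k\beta_k^2}{(k+1)^2}\le2\sum_{k\ge0}\frac1{(k+1)^2}<4 .
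$$
Also, $(1-\eps)\beta_k-1/2\ge(1-2\eps)(\beta_k-1/2)$ because $\beta_k\ge1$. In view of~\eqref{eq:g},
\begin{equation}\label{eq:gain}
(1-\eps)k_0+\sum_{k\ge k_0}c_k\Big(a_k-\frac12\Big)\ge(1-2\eps)g-4 .
\end{equation}
\end{step}

\begin{step}[Step 3.]
\textit{Change of measure.} For $j\ge0$ let
$$
M_t^{(j)}=\exp\sum_{k\ge j}\Big(a_k(t)\phi_k(t)-\frac12a_k(t)^2c_k(t)\Big).
$$
The series converges because $a_k(t)\le(k+1)^2$ and $c_k(t)\le e^{-k}/\mu(t)$. Introduce the truncated weights and their average,
$$
\widehat M_t=\inf_{j\ge0}e^{(1-\eps)j}M_t^{(j)},\qquad S=\sum_t\mu(t)\widehat M_t .
$$
These are a.s.\ positive, since $M_t^{(j)}\to1$ as $j\to\infty$. Let $\E_t$ denote expectation under the probability measure with density $M_t^{(0)}$. Under this measure the layers are still independent and Gaussian with the same covariances, but $\phi_k(t')$ has mean $a_k(t)Q_k(t,t')$.

A maximum is at least as large as a weighted average. Hence, by~\eqref{eq:Y},
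$$
\vartheta_\Gamma(y)\ge\sum_t\mu(t)\,\E\Big[\frac{Y_t\widehat M_t}S\Big]=\sum_t\mu(t)\,\E_t\Big[\frac{Y_t\widehat M_t}{M_t^{(0)}S}\Big].
$$
Two applications of Jensen's inequality give
\begin{equation}\label{eq:split}
\log\vartheta_\Gamma(y)\ge\sum_t\mu(t)\,\E_t\log\frac{Y_t\widehat M_t}{M_t^{(0)}}-\log\sum_t\mu(t)\,\E_tS .
\end{equation}
The estimates in the next two steps also show that both terms are finite.
\end{step}

\begin{step}[Step 4.]
\textit{The second term in~\eqref{eq:split}.} We have $\E_tM_{t'}^{(j)}=e^{\rho_j(t,t')}$, where
$$
\rho_j(t,t')=\sum_{k\ge j}a_k(t)a_k(t')Q_k(t,t')\ge0 .
$$
Let $J(t,t')$ be the smallest $j\ge0$ with $\rho_j(t,t')\le1$. Taking $j=J(t,t')$ in the definition of $\widehat M_{t'}$, we get
$$
\E_t\widehat M_{t'}\le e^{1+(1-\eps)J(t,t')}.
$$
For $j\ge1$, Markov's inequality and~\eqref{eq:mass} yield
$$
(\mu\otimes\mu)(J=j)\le(\mu\otimes\mu)(\rho_{j-1}>1)\le\sum_{k\ge j-1}(k+1)^4e^{-k}\le Cj^4e^{-j}.
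$$
Consequently,
\begin{equation}\label{eq:denom}
\sum_t\mu(t)\,\E_tS\le e+C\sum_{j\ge1}j^4e^{-\eps j}\le C\eps^{-5}.
\end{equation}
\end{step}

\begin{step}[Step 5.]
\textit{The first term in~\eqref{eq:split}.} We fix $t$ again. Since $a_k=1$ for $k<k_0$,
\begin{equation}\label{eq:num}
\log\frac{Y_t\widehat M_t}{M_t^{(0)}}=-y_t+\sum_{k\ge k_0}\Big(\phi_k(t)-\frac{c_k}2\Big)+\inf_{j\ge0}A_j,
\end{equation}
where $A_j=(1-\eps)j+\log M_t^{(j)}-\log M_t^{(k_0)}$. The $\E_t$-expectation of the sum in~\eqref{eq:num} is $\sum_{k\ge k_0}c_k(a_k-1/2)$.

Under $\E_t$, the variables $\zeta_k=a_k(\phi_k(t)-a_kc_k)$ are independent zero-mean Gaussian with variances $a_k^2c_k$. For $j\ge k_0$, let $B_j=\sum_{k_0\le k<j}\zeta_k$ and let $V_j$ be its variance. By~\eqref{eq:above},
$$
(1+\eps)V_j/2\le(1+\eps)(1-\eps)^2(j-k_0)\le(1-\eps)(j-k_0),
$$
and therefore
$$
A_j=(1-\eps)j-V_j/2-B_j\ge(1-\eps)k_0-(B_j-\eps V_j/2).
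$$
For $j<k_0$, let $B_j=-\sum_{j\le k<k_0}\zeta_k$ and let $V_j$ be its variance. By~\eqref{eq:below}, $V_j/2\ge k_0-j$, so that again
$$
A_j=(1-\eps)j+V_j/2-B_j\ge(1-\eps)k_0-(B_j-\eps V_j/2).
$$

As $j$ moves away from $k_0$ in either direction, $\exp(\eps B_j-\eps^2V_j/2)$ is a martingale starting at $1$. By the maximal inequality, the supremum of $B_j-\eps V_j/2$ on either side exceeds $u\ge0$ with probability at most $e^{-\eps u}$. Hence $\E_t\inf_jA_j\ge(1-\eps)k_0-2/\eps$. Combining this with~\eqref{eq:num} and~\eqref{eq:gain}, we arrive at
$$
\E_t\log\frac{Y_t\widehat M_t}{M_t^{(0)}}\ge-y_t+(1-2\eps)\int_1^\infty\frac{\ell_t(s)}{s^2}\,ds-4-\frac2\eps .
$$
Inserting this bound and~\eqref{eq:denom} into~\eqref{eq:split} gives
$$
\log\vartheta_\Gamma(y)\ge(1-2\eps)\GG(\mu)-\langle\mu,y\rangle-4-2/\eps-\log(C\eps^{-5}),
$$
and the theorem follows.
\hfill$\Box$
\end{step}

\end{document}
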